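\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Multipliers of H\'enon maps]
{On H\'enon maps with the same multiplier spectrum}
\author{Claude}
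\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be polynomial automorphisms of $\C^2$ of positive
entropy, and assume that $f$ has two saddle points with different
unstable Lyapunov exponents. We prove that if $f$ and $g$ have the
same unmarked multiplier spectrum, then some iterate $f^k$ is
polynomially conjugate to $g^k$ or to $g^{-k}$. It suffices that the
spectra agree in positive proportion for infinitely many periods. As
a consequence, a general H\'enon map of any multidegree is determined
up to conjugacy by the multipliers of finitely many periods.
\end{abstract}

\maketitle

\section{Introduction}

The multiplier rigidity problem asks how much of a holomorphic
dynamical system can be read from the eigenvalues of its derivative
along periodic orbits. The eigenvalues are listed period by period,
and we are not told which orbit carries which eigenvalue.

For rational maps of the sphere, McMullen (\cite{M}) proved that,
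outside the flexible Latt\`es family, this list determines the map up
to finitely many choices. Z. Ji and J. Xie (\cite{JX}) showed that
for a general rational map there is only one choice.

In dimension two, the basic examples are the polynomial automorphisms
of $\C^2$ of positive entropy. Friedland and Milnor (\cite{FM})
showed that these are conjugate to compositions of H\'enon maps, and
studied the multipliers of fixed points in low degree. Recently
S. Cantat and R. Dujardin (\cite{CD}) obtained the analogue of
McMullen's theorem: a H\'enon map of given degree is determined up to
finitely many choices by its multipliers, or by its unstable
multipliers alone. The same holds for compositions, once the degrees
and Jacobians of the factors are fixed. Their proof rules out stable
algebraic families, and so does not describe how two maps with the
same spectrum are related. In a different direction, Dujardin and
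Favre (\cite{DF}) used the equidistribution of points of small height
(\cite{Y}, \cite{Le}) to show that two such maps, defined over a
number field and sharing a Zariski dense set of periodic points,
share an iterate.

In this paper, we ask whether two automorphisms with the same
multipliers have to be algebraically related. We show that they have
conjugate iterates, as soon as one of them, or a Galois conjugate of
one of them, has two saddle points with different exponents. From
this we deduce, with no further hypothesis, the analogue for H\'enon
maps of the theorem of Ji and Xie. We know of no automorphism which
violates the condition on exponents, but we have not proved that none
exists. To this extent the first result falls short of covering all
pairs.

The starting point is that an equality of multipliers is preserved by
the Galois group. If the matched pairs of periodic points satisfied
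no polynomial relation of small degree, then Galois invariance would
force the two points of a pair to be statistically independent. One
could then change the size of the first multiplier, by making the
orbit linger near a saddle, and leave the second unchanged. So there
is a relation, and we convert it into a conjugacy. The
equidistribution theorem needed for this has a power saving error
term, and is proved here by linear algebra.

\section{H\'enon maps}

Let $\Aut(\C^2)$ be the group of polynomial automorphisms. Conjugacy
always refers to this group. An element $f$ is {\em loxodromic} if
its dynamical degree $d=\lim(\deg f^n)^{1/n}$ is greater than one. By
\cite{FM}, it is then conjugate to a map
\[ f=h_r\circ\cdots\circ h_1,\qquad
h_i(x,y)=(y,\,P_i(y)-\delta_ix),\]
with $\delta_i\ne0$, $d_i=\deg P_i\geq2$ and $d=d_1\cdots d_r$. We
call any such composition a {\em H\'enon map}, of multidegree
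$(d_1,\dots,d_r)$. Its Jacobian is the constant
$J=\delta_1\cdots\delta_r$, and $\deg f^n=d^{|n|}$. The set $\sK_f$
of points with bounded orbit is compact.

Read the indices of $P_i,\delta_i,d_i$ modulo $r$, and define
polynomials $x_i$, $i\in\Z$, by
\begin{equation}\label{rec}
x_0=x,\qquad x_1=y,\qquad x_{i+1}+\delta_ix_{i-1}=P_i(x_i).
\end{equation}
Then $x_i\circ f=x_{i+r}$. The fixed point scheme of $f^n$ is given
by the relations (\ref{rec}) with $i\in\Z/nr\Z$. Their leading terms
$x_i^{d_i}$ are pairwise coprime, so this scheme is finite and flat
of degree $d^n$ over the space of coefficients. We denote its set of
points by $\Fix(f^n)$, and put $\Per(f)=\bigcup_n\Fix(f^n)$.

\subsection{Standard monomials}
A {\em standard monomial} is a finite product $\prod x_i^{e_i}$ with
$0\le e_i<d_i$ (compare \cite{Bo}). For an interval $I$, let $R_I$ be
the span of the standard monomials involving only indices in $I$. Put
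$w(D)=1+\log_2D$.

\begin{lemma}\label{window}
The standard monomials of degree at most $D$ form a basis for the
polynomials of degree at most $D$, and they lie in
$R_{[-w(D),w(D)]}$. Composition with $f^a$ carries $R_I$ to
$R_{I+ar}$. If $I$ and $I'$ are disjoint, then $R_I\cap R_{I'}=\C$,
and the multiplication map $R_I\otimes R_{I'}\to\C[x,y]$ is
injective.
\end{lemma}

\begin{proof}
By (\ref{rec}), the top homogeneous part of $x_i$ is a nonzero
multiple of $y^{d_1\cdots d_{i-1}}$ for $i\ge1$, and of
$x^{d_{i+1}\cdots d_0}$ for $i\le0$. By the uniqueness of mixed radix
expansions, each $x^ay^b$ is, up to a scalar, the top part of exactly
one standard monomial. Further $\deg x_i\ge2^{|i|-1}$. All the
assertions follow.
\end{proof}

\begin{lemma}\label{curve}
A curve of degree $D$ in $\C^2$ contains at most
$Dd^{\lceil n/2\rceil}$ points of $\Fix(f^n)$.
\end{lemma}

\begin{proof}
The finite set $\Fix(f^n)$ is the common zero set of the two
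coordinates of $f^{\lceil n/2\rceil}-f^{-\lfloor n/2\rfloor}$. A
general linear combination of them vanishes on no component of the
curve, and B\'ezout's theorem applies.
\end{proof}

\subsection{The tree}
By the theorem of Jung, $\Aut(\C^2)$ is an amalgam, and acts on a
tree (see \cite{FM}, \cite{La}). The vertices are the coordinate
systems $(u,v)$ of $\C^2$ and the single coordinates $u$, each taken
up to affine changes, and $(u,v)$ is joined to $u$. An automorphism
$\vp$ acts by composition with $\vp^{-1}$. It moves the vertex
$v_0=(x,y)$ by at most $2\log_2\deg\vp$, since degrees multiply along
reduced words. A H\'enon map $f$ acts as a translation of length $2r$
along the axis
\[ \dots,\ x_0,\ (x_0,x_1),\ x_1,\ (x_1,x_2),\ x_2,\ \dots\]

Suppose that $\sigma\in\Aut(\C^2)$ fixes the vertices $x_j$ for
$j=i-1,i,i+1$, say $x_j\circ\sigma=\alpha_jx_j+\beta_j$. Since
$x_{i-1}$ and $x_i$ are algebraically independent, (\ref{rec}) gives
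\begin{equation}\label{sym}
\alpha_{i+1}=\alpha_{i-1},\qquad
P_i(\alpha_it+\beta_i)=\alpha_{i+1}P_i(t)+\beta_{i+1}
+\delta_i\beta_{i-1}.
\end{equation}
Let $c_i$ be the mean of the roots of $P_i$. Comparing the top two
coefficients, we get
\begin{equation}\label{sym2}
\alpha_{i+1}=\alpha_i^{d_i},\qquad \beta_i=(1-\alpha_i)c_i.
\end{equation}
The next lemma is a uniform version of an argument of Lamy
(\cite{La}).

\begin{lemma}\label{tree}
There is a constant $L_0$, depending only on $d$, with the following
property. Let $f,g$ be H\'enon maps of degree $d$, and let
$\vp\in\Aut(\C^2)$. Suppose that the axes of $f$ and
$\vp^{-1}g\vp$ share a segment of length $L_0$. Then
$\vp f^k=g^{\pm k}\vp$ for some $1\le k\le L_0$. Moreover
$\deg(g^j\vp f^i)\le d$ for some $i,j\in\Z$.
\end{lemma}

\begin{proof}
If $\sigma$ fixes $x_i,\dots,x_{i+3}$, then (\ref{sym}) and
(\ref{sym2}) show that $\alpha_{i+1}$ determines $\sigma$, and is a
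root of unity of order dividing $d_{i+1}d_{i+2}-1$. So the pointwise
stabilizer of a segment of length $7$ in the axis of $f$ has fewer
than $d^2$ elements.

Let $g$ have $r'$ factors, and put $h=\vp^{-1}g\vp$. For a suitable
sign, $F=f^{r'}$ and $H=h^{\pm r}$ translate the common segment in
the same direction, by the same length $2rr'\le2(\log_2d)^2$. If
$L_0$ is large, the elements $F^{-j}H^j$, $0\le j\le d^2$, all fix
its initial piece of length $7$. Two of them coincide, so $F^j=H^j$
for some $1\le j\le d^2$. Comparing dynamical degrees gives $r=r'$.

The common segment contains a vertex in the $h$-orbit of
$\vp^{-1}v_0$. After replacing $\vp$ by a suitable $g^j\vp f^i$, we
therefore have $\vp^{-1}v_0=(x_t,x_{t+1})$ with $0\le t<r$. Then
$\deg\vp\le d$.
\end{proof}

\subsection{Theorems of Bedford, Lyubich and Smillie}
A point $o$ of period $n$ is a {\em saddle} if the eigenvalues of
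$Df^n(o)$ satisfy $|\lambda^u|>1>|\lambda^s|$. We call $\lambda^u$
its unstable multiplier, and $\chi(o)=n^{-1}\log|\lambda^u|$ its {\em
exponent}.

Let $G^\pm\ge0$ be the Green functions of $f$. They are continuous
and plurisubharmonic, and $G^\pm\circ f=d^{\pm1}G^\pm$. Put
$T^\pm=dd^cG^\pm$. Then $\mu_f=T^+\wedge T^-$ is an ergodic invariant
probability measure on $\sK_f$. Its Lyapunov exponents satisfy
$\chi_f>0>\chi_f^-=\log|J|-\chi_f$. We refer to \cite{BLS1} for these
facts. Two further results will be used.

\begin{theorem}[\cite{BLS2}]\label{bls}
The number of saddles of exact period $n$ is $(1-o(1))d^n$. The
uniform probability measure on $\Fix(f^n)$ converges to $\mu_f$.
\end{theorem}

\begin{theorem}[{\cite[Sections 8 and 9]{BLS1}}]\label{laminar}
Let $o$ be a saddle, and let $X$ be a set of full $\mu_f$-measure.
There is a nonzero uniformly laminar current
$\int[\Delta]\,dm^+(\Delta)\le T^+$, whose discs are pieces of the
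Pesin stable manifolds of points of $X$, and meet $W^u(o)$
transversally. The same holds for $T^-$, with stable and unstable
interchanged. The wedge product of two uniformly laminar currents,
dominated by $T^+$ and $T^-$ respectively, is obtained by
intersecting their discs, and is dominated by $\mu_f$.
\end{theorem}

\section{The main results and a reduction to number fields}

An automorphism $\sigma$ of the field $\C$ acts on the coefficients
of a map $f$. We denote the result by $f^\sigma$.

\begin{defn}
A loxodromic automorphism $f$ is {\em exceptional} if, for every
$\sigma$, all the saddles of $f^\sigma$ have the same exponent.
\end{defn}

\begin{example}
Take $\delta_i=1$ and $P_i(y)=2y+10y(y-1)$ for all $i$. Then $(0,0)$
and $(1,1)$ are saddles with different exponents, as the traces of
$Dh_i$ at these points are $-8$ and $12$. This persists under small
perturbations, including those which raise the degrees of the $P_i$.
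So in each multidegree there is a nonempty open set of maps having
two saddles with different exponents. A map whose coefficients are
algebraically independent over $\Q$ has a Galois conjugate in this
open set, and hence is not exceptional. In particular, the
exceptional maps lie in a countable union of proper subvarieties.
\end{example}

\begin{defn}
Points $p\in\Fix(f^n)$ and $q\in\Fix(g^n)$ are {\em linked} if
$Df^n(p)$ and $Dg^n(q)$ have the same trace, or have an eigenvalue in
common. A {\em matching in period $n$} is a set of linked pairs
$(p,q)$ in which no $p$ and no $q$ occurs twice.
\end{defn}

We can now state the main result.

\begin{theorem}\label{main}
Let $f,g$ be loxodromic automorphisms of $\C^2$ of dynamical degree
$d$, not both exceptional. Suppose that for some $\eta>0$ and for
infinitely many $n$, there is a matching in period $n$ with at least
$\eta d^n$ elements.

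Then for some $k\geq1$, bounded in terms of $d$, the map $f^k$ is
conjugate to $g^k$ or to $g^{-k}$.
\end{theorem}

The {\em trace spectrum} of $f$ in period $n$ is the multiset of the
$d^n$ numbers $\tr Df^n(p)$, where $p\in\Fix(f^n)$ is counted with
multiplicity. The {\em unstable spectrum} in period $n$ is the
multiset of unstable multipliers of the saddles of exact period $n$.

\begin{corollary}\label{cor}
Let $f,g$ be loxodromic automorphisms, not both exceptional. Suppose
that their trace spectra, or their unstable spectra, agree in
infinitely many periods. Then some $f^k$, $k\ge1$, is conjugate to
$g^k$ or to $g^{-k}$.
\end{corollary}

\begin{proof}
By Theorem \ref{bls}, the dynamical degrees are equal, and there are
matchings of size $(1-o(1))d^n$.
\end{proof}

\begin{remark}
The inverse has to be allowed, since $f$ and $f^{-1}$ have the same
spectra when $J=1$. Also, maps with conjugate $k$-th iterates have
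the same trace spectra in all periods divisible by $k$.
\end{remark}

\subsection{The general H\'enon map}

\begin{theorem}\label{generic}
Let $\sH$ be the variety of H\'enon maps of a given multidegree.
There are an integer $N$ and a dense Zariski open set $U\subset\sH$
with the following property. If $f\in U$, then every loxodromic
automorphism having the same trace spectra as $f$ in the periods
$n\le N$ is conjugate to $f$.
\end{theorem}

\begin{proof}
Suppose first that the coefficients of $f$ are algebraically
independent over $\Q$, and that $g$ has the same trace spectra as $f$
in all periods. By Corollary \ref{cor}, some conjugate $h$ of
$g^{\pm1}$ satisfies $h^k=f^k$. Then $\sigma=f^{-1}h$ fixes the axis
of $f$ pointwise. Putting $t=c_i$ in (\ref{sym}) and using
(\ref{sym2}), we get
\[ (1-\alpha_{i+1})\bigl(P_i(c_i)-c_{i+1}-\delta_ic_{i-1}\bigr)=0.\]
The second factor is nonzero, as the $c_j$ do not involve the
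constant term of $P_i$. Hence $\sigma=1$, and $g$ is conjugate to $f$
or $f^{-1}$. In the latter case, the trace spectrum of $f$ in period
$n$ would be stable under multiplication by the transcendental number
$J^n$. This is impossible, since a saddle has nonzero trace.

There are finitely many multidegrees with product $d$. Let $\sH'$ be
the variety attached to one of them. Equality of the trace spectra in
the periods $n\le N$ defines a decreasing sequence of closed subsets
of $\sH\times\sH'$, defined over $\Q$. Choose $N$ beyond which these
sequences are constant. By Lemma \ref{tree}, conjugate H\'enon maps
are conjugate by an automorphism of degree at most $d$. So the set of
$f\in\sH$ for which the assertion fails is constructible over $\Q$.
It misses the generic point, and is therefore not Zariski dense.
\end{proof}

\subsection{A reduction}

\begin{theorem}\label{nf}
Let $f,g$ be H\'enon maps of degree $d$, with coefficients in a
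number field $K\subset\C$. Suppose that $f$ has a saddle $o$ with
$\chi(o)\ne\chi_f$, and that there are matchings as in Theorem
\ref{main}. Then $\vp f^k=g^{\pm k}\vp$ for some $1\le k\le L_0$ and
some $\vp\in\Aut(\C^2)$ of degree at most $d$.
\end{theorem}

\begin{proposition}
Theorem \ref{nf} implies Theorem \ref{main}.
\end{proposition}

\begin{proof}
We may assume that $f$ and $g$ are H\'enon maps. After interchanging
them and applying an automorphism of $\C$ to both, we may assume that
$f$ has two saddles with different exponents. Let $V$ be the Zariski
closure over $\bar\Q$ of the point $(f,g)$ in the space of
coefficients. The points $(f_0,g_0)\in V(\bar\Q)$ lying in a small
Euclidean neighbourhood of $(f,g)$ are Zariski dense in $V$. For each
of them, $f_0$ has two saddles with different exponents, and one of
these exponents differs from $\chi_{f_0}$.

Extend the specialization $(f,g)\mapsto(f_0,g_0)$ to the periodic
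points. By finiteness and flatness, it carries the fixed points of
$f^n$ onto those of $f_0^n$, respecting multiplicities. Two points
can merge only at a multiple point. By Theorem \ref{bls} for $f_0$,
this affects $o(d^n)$ points, and likewise for $g$. Linked pairs
remain linked. So Theorem \ref{nf} applies to $(f_0,g_0)$.

The conclusion of Theorem \ref{nf} is a condition constructible over
$\Q$. It holds on a Zariski dense subset of $V$, and hence at the
generic point $(f,g)$.
\end{proof}

From now on, $f,g,K$ and $o$ are as in Theorem \ref{nf}. The next two
sections prepare the arithmetic and the dynamical ingredients, and
the last two contain the proof. The letter $C$ denotes constants
depending only on these data and on $\eta$.

\section{Galois invariant sets of periodic points}

Let $\sP=\Per(f)\times\Per(g)\subset\bar\Q^4$. It carries an action
of $G_K={\rm Gal}(\bar\Q/K)$. We use the supremum norm on $\C^4$.

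\begin{defn}
A finitely supported probability measure $\nu$ on $\sP$ is {\em
$D$-generic} if $\nu(H=0)\le D^{-5}$ for every nonzero polynomial $H$
on $\C^4$ of degree at most $D$.
\end{defn}

\begin{theorem}\label{equi}
Let $\nu$ be $G_K$-invariant and $D$-generic. Then for every
Lipschitz function $\psi$ on $\sK_f\times\sK_g$,
\[ \Bigl|\int\psi\,d\nu-\int\psi\,d(\mu_f\times\mu_g)\Bigr|
\le CD^{-1/50}\Lip(\psi).\]
\end{theorem}

This holds for any two H\'enon maps over $K$, and will also be used
with $g=f$. The proof combines three known devices: the product
formula for a determinant in a dynamical basis, as in Baker
(\cite{Ba}); the comparison of configurations by interpolation, as in
Lev and Ortega-Cerd\`a (\cite{LO}); and the principle that matrices
of small displacement rank have decaying singular values (see
\cite{BT}).

We may assume that $D$ is a large integer. Let $V_D$ be the space of
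polynomials of degree at most $D$ on $\C^4$, and let
$N=\dim V_D\le CD^4$. By Lemma \ref{window}, it has a basis
$e_1,\dots,e_N$, defined over $K$, whose elements are products of a
standard monomial for $f$ and one for $g$. Declare this basis to be
orthonormal. For $z=(z_1,\dots,z_N)\in\sP^N$, let
$A_z:V_D\to\C^N$ be evaluation at the points $z_i$. Put $s=D^{1/4}$.
Let $S_z\subset V_D$ be the span of the singular vectors of $A_z$
with singular value less than $e^{-s}$, and let $b(z)=\dim S_z$. Thus
\begin{equation}\label{sv}
\|A_zu\|\ge e^{-s}\|u\|\qquad\text{for }u\perp S_z.
\end{equation}

\begin{lemma}\label{det}
We have $\|A_z\|\le D^C$ for all $z\in\sP^N$. Let $\nu$ be as in
Theorem \ref{equi}, and let $z$ have law $\nu^N$. Then $A_z$ is
invertible with probability at least $1-C/D$. Conditionally on this
event, $\E\,b(z)\le CND^{-1/5}$.
\end{lemma}

\begin{proof}
For each place $v$ of $K$, fix an extension to $\bar\Q$. Given
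$p\in\Per(f)$, apply (\ref{rec}) at an index where $|x_i(p)|_v$ is
largest. This bounds all $|x_i(p)|_v$ by a constant $\rho_v\ge1$,
which is independent of $p$ and equals $1$ for almost all $v$. We
choose $\rho_v$ to serve for $g$ as well. Each $e_j$ is a product of
at most $C\log D$ such coordinates. Hence $\|A_z\|\le D^C$, and
\[ \log|\det A_z|_v\le C_vN\log D,\]
where $C_v=0$ for almost all $v$.

Any $i<N$ points lie on a hypersurface of degree at most $D$. If
$z_{i+1}$ avoids it, then the corresponding row of $A_z$ is
independent of the previous rows. So $\det A_z=0$ with probability at
most $ND^{-5}\le C/D$.

The conditional law is $G_K$-invariant. The product formula therefore
gives $\sum_v[K_v:\Q_v]\,\E\log|\det A_z|_v=0$. It follows that
$\E\log|\det A_z|\ge-CN\log D$ at the given complex embedding. On the
other hand, $\log|\det A_z|\le CN\log D-s\,b(z)$. Thus
$\E\,b(z)\le CN(\log D)/s$.
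\end{proof}

\begin{lemma}\label{compare}
Let $z,z'\in\sP^N$, with $A_z$ invertible, and put $\rho=D^{-1/50}$.
For $I\subset\{1,\dots,N\}$, let $I'$ be the set of $j$ such that
$z'_j$ is within $3\rho$ of some $z_i$, $i\in I$. Then
\[ |I|\le|I'|+b(z')+C\rho^{-8}\bigl(ND^{-2/3}+b(z)\bigr).\]
\end{lemma}

\begin{proof}
Partition $I$ into at most $C\rho^{-8}$ nonempty sets $I_c$, indexed
by points $c\in\C^4$, such that $z_i$ is within $\rho$ of $c$ for
$i\in I_c$. Put $m=\lceil D^{1/3}\rceil$, and let $y_1,\dots,y_4$ be
the coordinates on $\C^4$. Let $U_c$ be the space of $u\in V_{D-m}$
such that
\[ u(z_i)=0\quad(i\notin I_c),\qquad
(y_t-c_t)^mu\perp S_z\quad(1\le t\le4).\]
Then $\dim U_c\ge|I_c|-CmN/D-4b(z)$. The spaces $A_zU_c$ are mutually
orthogonal, so the sum $U$ of the $U_c$ is direct.

Let $u\in U_c$ and $j\notin I'$. For some $t$ we have
$|y_t(z'_j)-c_t|\ge2\rho$. By (\ref{sv}), the polynomial
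$(y_t-c_t)^mu$ has norm at most $e^s\rho^m\|A_zu\|$. Evaluating it at
$z'_j$ gives
\[ |u(z'_j)|\le2^{-m}e^sD^C\|A_zu\|.\]
Summing over $c$, we get $|u(z'_j)|\le2^{-m}e^sD^C\|u\|$ for all
$u\in U$ and $j\notin I'$.

If $\dim U>|I'|+b(z')$, there is a nonzero $u\in U$ which is
orthogonal to $S_{z'}$ and vanishes at $z'_j$ for all $j\in I'$. Then
$\|A_{z'}u\|\le2^{-m}e^sD^C\|u\|$. For large $D$ this contradicts
(\ref{sv}) for $z'$. Hence $\dim U\le|I'|+b(z')$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
We may assume that $\Lip(\psi)=1$ and $0\le\psi\le C$. Apply Lemma
\ref{compare} to the sets $I=\{i:\psi(z_i)>t\}$ and integrate in $t$.
This gives
\[ \frac1N\sum_i\psi(z_i)-\frac1N\sum_j\psi(z'_j)\le3\rho
+C\rho^{-8}\Bigl(D^{-2/3}+\frac{b(z)+b(z')}N\Bigr).\]
Let $\nu'$ be another $G_K$-invariant $D$-generic measure. Draw $z$
from $\nu$ and $z'$ from $\nu'$, with the conditional laws of Lemma
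\ref{det}, and take expectations. The conditioning changes the
expectation of the left side by at most $C/D$. By symmetry,
\[ \Bigl|\int\psi\,d\nu-\int\psi\,d\nu'\Bigr|\le CD^{-1/50}.\]
Now take for $\nu'$ the uniform measure on
$\Fix(f^n)\times\Fix(g^n)$. By Lemma \ref{curve}, applied in each
factor, it is $D$-generic for all large $n$. Let $n\to\infty$ and use
Theorem \ref{bls}.
\end{proof}

\section{Orbits which linger near a saddle}

For $z\in\sK_f$ and integers $i<j$, $\ell\ge1$, put
\[ \Lambda_\ell(z;i,j)=\frac1\ell
\log\|Df^{(j-i)\ell}(f^{i\ell}z)\|.\]
This is a function of $z\in\sK_f$ with Lipschitz constant at most
$e^{C(|i|+|j|)\ell}$. Let $\kappa_i=\chi(o)$ for $i=-1,0$, and
$\kappa_i=\chi_f$ for all other $i$.

\begin{proposition}\label{rare}
For all large $\ell$ there are a Borel set $E_\ell\subset\sK_f$ and a
function $\theta_\ell:\sK_f\to[0,1]$ such that:
\begin{enumerate}
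\item $\theta_\ell=1$ on $E_\ell$, and
$\Lip(\theta_\ell)\le e^{C\ell}$;
\item $C^{-1}d^{-2\ell}\le\mu_f(E_\ell)\le\int\theta_\ell\,d\mu_f
\le Cd^{-2\ell}$;
\item for fixed $i<j$, we have
$\Lambda_\ell(z;i,j)\to\kappa_i+\dots+\kappa_{j-1}$ as
$\ell\to\infty$, uniformly for $z\in E_\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F=f^m$ fix $o$, and put $t=\lfloor\ell/m\rfloor$. Choose
holomorphic coordinates $(u,v)$ at $o$ in which the local unstable
and stable manifolds are the horizontal and vertical axes. Choose
small concentric bidiscs $U''\Subset U\Subset U'$. Let $\theta$ be a
Lipschitz function with values in $[0,1]$, supported in $U$ and equal
to $1$ on $U''$. Put $\theta_\ell=\prod_{|j|\le t}\theta\circ F^j$.
Its Lipschitz constant on $\sK_f$ is at most $e^{C\ell}$.

Let $\Omega$ be the set of $z$ with $F^jz\in U'$ for all $|j|\le t$.
By the graph transform, the map $z\mapsto(u(F^tz),v(F^{-t}z))$ is a
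biholomorphism of $\Omega$ onto $U'$: each fibre is the intersection
of a vertical and a horizontal graph. It takes the support of
$\theta_\ell$ into $U$. On $\Omega$ we have
$0\le G^\pm\le Cd^{-\ell}$. The Chern--Levine--Nirenberg inequality
for $U\Subset U'$ now gives the upper bound in (2).

Take the families of stable discs $\Delta$ and unstable discs
$\Delta'$ given by Theorem \ref{laminar}. We shrink the families and
move them by a fixed iterate. By the inclination lemma, we may then
assume that the $\Delta$ are vertical graphs in $U'$, as
$C^1$-close to the vertical axis as we wish. Similarly the $\Delta'$
are horizontal graphs, close to the horizontal axis.

Passing to a subfamily of positive measure, we may also assume that
the following estimates hold as $b\to\infty$, uniformly in $\Delta$,
$z\in\Delta$ and $0\le a\le b$:
\begin{equation}\label{pesin}
\begin{split}
\log\|Df^b(z)|_{T_z\Delta}\|&\le b\chi_f^-+o(b),\\
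\log\|Df^{b-a}(f^az)\|&\le(b-a)\chi_f+o(b).
\end{split}
\end{equation}
Indeed, by Pesin theory the diameter of the image under $f^b$ of a
slightly larger disc is at most $e^{b\chi_f^-+o(b)}$, and Cauchy's
estimate gives the first inequality. For the second, use
submultiplicativity to bound the left side, up to $O(L)$, by a
Birkhoff sum of the continuous function $L^{-1}\log\|Df^L\|$. The
orbit of $z$ is asymptotic to a $\mu_f$-typical orbit, and the
integral of this function tends to $\chi_f$ as $L\to\infty$. Egorov's
theorem gives the uniformity in $\Delta$. We arrange the analogous
estimates for $f^{-1}$ on the discs $\Delta'$.

Pull back $\Delta$ by $t$ graph transforms in $U'$, and push $\Delta'$
forward by $t$ graph transforms. The resulting graphs meet in exactly
one point $z$, at an angle bounded away from zero, and $F^jz\in U''$
for $|j|\le t$. Let $E_\ell$ be the set of these points. Each of the
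two transverse measures has been multiplied by $d^{-mt}$. So Theorem
\ref{laminar} gives the lower bound in (2), and (1) is clear.

Let $z\in E_\ell$. For $|j|\le t$, the point $F^jz$ is close to $o$,
exponentially in $t-|j|$. Together with (\ref{pesin}) and its
analogue for $f^{-1}$, this gives the upper bound in (3). Here we use
that $\|A^{-1}\|=\|A\|/|\det A|$ for $2\times2$ matrices.

For the lower bound, fix $M\geq1$ and put
$\Phi=\chi(o)+(M-1)\chi_f$. Let $\xi^s,\xi^u$ be unit tangent vectors
at $z$ to the vertical and horizontal graphs. The inclination lemma
and (\ref{pesin}) give
\[ \|Df^{M\ell}\xi^s\|\le|J|^{M\ell}e^{-\ell\Phi+o(\ell)},\qquad
\|Df^{-M\ell}\xi^u\|\le e^{-\ell\Phi+o(\ell)}.\]
As the angle between $\xi^s$ and $\xi^u$ is bounded below, the first
inequality implies $\|Df^{M\ell}\xi^u\|\ge e^{\ell\Phi-o(\ell)}$.
Hence $\Lambda_\ell(z;-M,M)\ge2\Phi-o(1)$. By submultiplicativity,
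and the upper bounds on $[-M,i]$ and $[j,M]$, we get the lower bound
on every subinterval $[i,j]$.
\end{proof}

To pass from norms to traces, we use a simple case of the avalanche
principle of Goldstein and Schlag (\cite{GS}).

\begin{lemma}\label{avalanche}
Fix $k\ge2$, $\gamma>0$ and $0<\ve<\gamma/(4k)$, and real numbers
$a_i$, $i\in\Z/k\Z$. Suppose that $A_i\in GL_2(\C)$ satisfy
$|\det A_i|\le e^{-\gamma\ell}\|A_i\|^2$ and
\[ \Bigl|\frac1\ell\log\|A_i\|-a_i\Bigr|\le\ve,\qquad
\frac1\ell\log\|A_{i+1}A_i\|\ge a_i+a_{i+1}-\ve.\]
If $\ell$ is large, then $\ell^{-1}\log|\tr(A_k\cdots A_1)|$ is
within $5k\ve$ of $\sum a_i$.
\end{lemma}

\begin{proof}
Write $A_i=\|A_i\|(u_iv_i^*+O(e^{-\gamma\ell}))$ with unit vectors
$u_i,v_i$. The hypothesis gives
$|v_{i+1}^*u_i|\ge\frac12e^{-3\ve\ell}$. The trace equals
$\prod\|A_i\|$ times $\prod v_{i+1}^*u_i+O(e^{-\gamma\ell})$, and the
error term is negligible.
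\end{proof}

\section{Proof of Theorem \ref{nf}: an algebraic relation}

Let $n$ be one of the periods having a matching of size at least
$\eta d^n$. The set of linked pairs is stable under $G_K$, under
$f\times1$ and under $1\times g$. Average the uniform measure on the
matching over these three actions. We obtain a probability measure
$\nu_n$ on the linked pairs, invariant under all three. Both its
marginals give mass at most $\eta^{-1}d^{-n}$ to each point.

\begin{proposition}\label{nongeneric}
Let $\beta>0$. For all large $n$ there is an integer
$D\le e^{\beta n}$ with the following property. Let $\nu\le2\nu_n$ be
a probability measure invariant under $G_K$ and $1\times g$. Then
$\nu$ is not $D$-generic.
\end{proposition}

\begin{proof}
We shall fix a large integer $k$, then a small $\ve>0$, and put
$\ell=\lfloor n/k\rfloor$. The constants $B,B_0,M,B_1,B_2$ below do
not depend on $k$ or $\ve$. Define
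\[ \tau_f(z)=\min\Bigl(1,\
\frac{|\Lambda_\ell(z;0,1)-\chi_f|+|\Lambda_\ell(z;0,2)-2\chi_f|}
{\ve}\Bigr),\]
and define $\tau_g$ in the same way for $g$. By the subadditive
ergodic theorem, $\int\tau_f\,d\mu_f$ and $\int\tau_g\,d\mu_g$ tend
to zero as $\ell\to\infty$. Choose $B\geq1$ such that
$\theta_\ell,\tau_f,\tau_g$ have Lipschitz constants at most
$e^{B\ell}$ for large $\ell$. Put
\[ B_0=50(B+3\log d),\qquad D_0=\lceil e^{B_0\ell}\rceil,\qquad
M=\lceil3B_0\rceil+3.\]
Then $(M-2)\ell>2w(D_0)$ for large $\ell$. Choose $B_1\ge B$ so large
that Proposition \ref{rare}(3), for $-M\le i<j\le M$, remains true on
the $e^{-B_1\ell}$-neighbourhood of $E_\ell$ in $\sK_f$. Put
\[ \psi(z)=\theta_\ell(z)\max\bigl(0,\,
1-e^{B_1\ell}{\rm dist}(z,E_\ell)\bigr),\]
and let $B_2=50(B_1+3\log d)$ and $D=\lceil e^{B_2\ell}\rceil$. If
$k$ is large, then $D\le e^{\beta n}$.

Suppose that $\nu$ is $D$-generic. By Theorem \ref{equi}, Proposition
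\ref{rare} and the invariance under $1\times g$,
\begin{equation}\label{one}
\int\psi(p)\,d\nu\ge C^{-1}d^{-2\ell},\qquad
\int\theta_\ell(p)\tau_g(g^{i\ell}q)\,d\nu=o(d^{-2\ell})
\end{equation}
for every $i$.

Next let $j=i\ell$, with $M-2\le|i|\le k/2+2$. We claim that the law
of $(p,f^jp)$ under $\nu$ is $D_0$-generic. Let $H\ne0$ have degree
at most $D_0$, and put $a=\lfloor j/2\rfloor$. As $|j|>2w(D_0)$,
Lemma \ref{window} shows that the polynomial $H(f^{-a}z,f^{j-a}z)$ is
nonzero. Its degree is at most $D_0d^{|j|/2+1}$, and $|j|\le2n/3$. By
Lemma \ref{curve}, $H(p,f^jp)$ vanishes with probability at most
$CD_0d^{-n/6}$. This is less than $D_0^{-5}$ if $k$ is large, which
proves the claim. Theorem \ref{equi} for the pair $(f,f)$ gives
\begin{equation}\label{two}
\int\theta_\ell(p)\tau_f(f^{i\ell}p)\,d\nu=o(d^{-2\ell}).
\end{equation}

Since $\psi\le\theta_\ell$ and $k$ is fixed, (\ref{one}) and
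(\ref{two}) yield, for large $n$, a linked pair $(p,q)$ with
$\psi(p)>0$ such that
\[
\begin{split}
\tau_f(f^{i\ell}p)&<1\quad\text{for }M-2\le|i|\le k/2+2,\\
\tau_g(g^{i\ell}q)&<1\quad\text{for }|i|\le k/2+2.
\end{split}
\]
Starting at time $-\lfloor k/2\rfloor\ell$, cut the orbits of $p$ and
$q$ into $k$ blocks of length $\ell$, adding the remainder to the
last block. The remainder has length less than $k$, so it changes the
logarithms of norms only by bounded amounts. We have thus controlled
the norm of the derivative along each block, and along each pair of
cyclically consecutive blocks. If $\ve$ is small, Lemma
\ref{avalanche} applies with $2\ve$ in place of $\ve$. For $p$ we
take $a_i=\kappa_i$, and for $q$ we take $a_i=\chi_g$. The condition
on determinants holds because $o$, $\mu_f$ and $\mu_g$ are all of
saddle type. With $\omega=2(\chi(o)-\chi_f)/k\neq0$, we obtain
\[ \frac1n\log|\tr Df^n(p)|=\chi_f+\omega+O(\ve),\qquad
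\frac1n\log|\tr Dg^n(q)|=\chi_g+O(\ve).\]
For $k$ large, the squares of these traces are exponentially larger
than the determinants. So up to $O(\ve)$, the numbers
$n^{-1}\log|\lambda|$ for the eigenvalues $\lambda$ are
\[ \{\chi_f+\omega,\ \chi_f^--\omega\}\ \text{ at }p,\qquad
\{\chi_g,\ \chi_g^-\}\ \text{ at }q.\]
These two sets are disjoint for all large $k$. Fix such a $k$, and
then take $\ve$ small enough. The two derivatives then have different
traces and no common eigenvalue. This contradicts the fact that $p$
and $q$ are linked.
\end{proof}

\begin{proposition}\label{relation}
Let $\ve>0$. For all large $n$ there is a nonzero polynomial
$H(p,q)$ of degree at most $e^{\ve n}$, each of whose irreducible
factors involves $p$, such that
\[ \nu_n\{(p,q):H(p,g^jq)=0\text{ for some }j\}\ge2/5.\]
\end{proposition}

\begin{proof}
We may assume that $\ve<\frac12\log d$. Let $D$ be given by
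Proposition \ref{nongeneric} with $\beta=\ve/12$. Let $\Omega$ be a
subset of the support of $\nu_n$, stable under $G_K$ and $1\times g$,
with $\nu_n(\Omega)\ge1/2$. Let $\nu$ be the normalized restriction
of $\nu_n$ to $\Omega$. There is a polynomial $Q\ne0$ of degree at
most $D$ with $\nu(Q=0)>D^{-5}$. As the points are algebraic, we may
take $Q$ with coefficients in a finite Galois extension of $K$.

Let $\Omega_1$ be the set of points of $\Omega$ at which a proportion
at least $D^{-5}/2$ of the conjugates of $Q$ vanish. It is
$G_K$-stable, and $\nu(\Omega_1)\ge D^{-5}/2$. Choose
$\lceil5D^5n\log d\rceil$ conjugates independently at random. A given
point of $\Omega_1$ is a zero of none of them with probability at
most $d^{-5n/2}$, and $|\Omega_1|\le d^{2n}$. So some product of
conjugates, of degree at most $CnD^6$, vanishes on $\Omega_1$.

Begin with $\Omega$ equal to the support of $\nu_n$. Remove the
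translates of $\Omega_1$ under $1\times g$, and repeat. After at most
$2D^5+1$ steps, the remaining mass is less than $1/2$. The product of
the polynomials obtained has degree at most $CnD^{11}\le e^{\ve n}$.
Finally, discard its factors which depend only on $q$. By Lemma
\ref{curve}, this loses mass at most $Cne^{\ve n}d^{-n/2}=o(1)$.
\end{proof}

\section{Proof of Theorem \ref{nf}: the conjugacy}

Write $\Theta_{a,b}=f^a\times g^b$. By a {\em correspondence} we mean
an irreducible surface in $\C^2\times\C^2$ which dominates both
factors.

\subsection{Correspondences whose degree grows slowly}

\begin{proposition}\label{rigid}
There is a constant $L$, depending only on $d$, with the following
property. Let $W$ be a correspondence, and let $D\geq2$. Suppose that
$W$ and $\Theta_{a,b}W$ have degree at most $D$, where
$|a|\ge L\log D$. Then the conclusion of Theorem \ref{nf} holds.
\end{proposition}

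\begin{proof}
Let $U\subset\C^2$ be the largest Zariski open set over which the
first projection of $W$ is finite and \'etale. We claim that its
complement lies in a curve of degree at most $5D^2$. Each linear form
on the second factor satisfies on $W$ an irreducible equation over
$\C[x,y]$, of total degree at most $D$. Take these equations for the
two coordinates, and for a linear form which generates the extension
of function fields. Remove from $\C^2$ the zeros of their leading
coefficients, and of the discriminant of the third equation. Over
what remains, $W$ maps finitely and birationally onto a finite
\'etale cover. That cover is normal, so the map is an isomorphism.
This proves the claim.

Let $u$ be a reduced equation for the one-dimensional part of
$\C^2\setminus U$. The corresponding equation for $\Theta_{a,b}W$ is
$u\circ f^{-a}$. Both have degree at most $5D^2$, and
$|a|>2w(5D^2)$ if $L$ is large. By Lemma \ref{window}, $u$ is
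constant. So $U$ has finite complement, and is simply connected. It
follows that $W$ is the graph of a morphism over $U$. This morphism
extends to a dominant polynomial map $\vp:\C^2\to\C^2$, whose graph
is $W$. Further, $\Theta_{a,b}W$ is the graph of
$\vp'=g^b\vp f^{-a}$. Both $\vp$ and $\vp'$ have degree at most $D$.

The maps $\vp$ and $\vp f^{-a}=g^{-b}\vp'$ have degree at most
$d^{|b|}D$. By Lemma \ref{window}, $|a|\le2w(d^{|b|}D)$. For large
$L$ this forces $|b|>2w(5D^2)$. So the above argument applies to the
second projection also, and $\vp$ is an automorphism.

Put $h=\vp^{-1}g\vp$ and $v_1=\vp^{-1}v_0$. The vertices $v_0$ and
$f^{-a}v_0$ lie on the axis of $f$. The vertices $v_1$ and
$h^{-b}v_1$ lie on the axis of $h$. In the tree, we have
\[ {\rm dist}(v_0,v_1)\le2\log_2D,\]
\[ {\rm dist}(f^{-a}v_0,h^{-b}v_1)={\rm dist}(\vp'v_0,v_0)
\le2\log_2D.\]
So the two axes share a segment of length at least
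$2|a|-4\log_2D$. For large $L$ this exceeds $L_0$, and Lemma
\ref{tree} applies.
\end{proof}

\subsection{Construction of the correspondence}
We shall fix a large integer $m$, and then a small $\ve>0$. Let $n$
be large, and let $H$ be given by Proposition \ref{relation}. For a
linked pair $(p,q)$, consider the set
\[ \{(i,j)\in\Z^2\cap[0,n)^2:\ H(f^ip,g^jq)=0\}.\]
By the invariance of $\nu_n$ under $f\times1$, each value of $i$
occurs in this set with probability at least $2/5$. So with
probability at least $1/4$, the set contains $n/5$ or more points
with distinct first coordinates.

Suppose this is so. Cut $[0,n)^2$ into $100$ equal squares. One of
them contains at least $n/500$ of these points. Order the points in
it by their first coordinate, and divide them into three consecutive
groups, each having at least $n/1600$ points. Now cut $[0,n)^2$ into
$m^2$ equal squares. The first group contains two points in the same
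small square, whose first coordinates differ by at least
$n/(1700m^2)$. So does the third group.

There are at most $n^8$ possibilities for the four points so
obtained. Take the most likely one, and use the invariance of $\nu_n$
to translate its first point to the origin. We get integer vectors
$(a_t,b_t)$, $1\le t\le4$, with $(a_1,b_1)=(0,0)$, such that:
\begin{enumerate}
\item $|a_t|,|b_t|\le n/10$ for all $t$, and $|a_3|\ge n/1600$;
\item for $t=1,3$, we have
\[ \frac n{1700m^2}\le|a_{t+1}-a_t|\le\frac nm,\qquad
|b_{t+1}-b_t|\le\frac nm;\]
\item the common zero set $Z$ of the polynomials
$H_t=H\circ\Theta_{a_t,b_t}$ satisfies $\nu_n(Z)\ge n^{-8}/4$.
\end{enumerate}

By (1) and B\'ezout's inequality, the sum of the degrees of the
components of $Z$ is at most $e^{4\ve n}d^{2n/5}$. Those components
which do not dominate a given factor project into a curve of at most
this degree. By Lemma \ref{curve} and the bound on the marginals of
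$\nu_n$, they have total mass at most $Ce^{4\ve n}d^{-n/10}$. For
small $\ve$ this is negligible compared to (3). So $Z$ has a
component $W$ which dominates both factors.

The polynomials $H_1$ and $H_2$ are coprime. For let $Q$ be a common
irreducible factor. Then $Q$ and $Q\circ\Theta_{a_2,b_2}^{-1}$ both
divide $H$, and so have degree at most $e^{\ve n}$. If $\ve$ is small
in terms of $m$, then $|a_2|>2w(e^{\ve n})$ by (2). By Lemma
\ref{window}, $Q$ does not involve $p$. This contradicts the choice
of $H$.

Hence $\{H_1=H_2=0\}$ has pure dimension two, and $W$ is one of its
components. So $W$ is a correspondence, of degree at most
\[ D=e^{2\ve n}d^{n/m}.\]
The polynomials $H$ and $H\circ\Theta_{a_4-a_3,\,b_4-b_3}$ vanish on
$\Theta_{a_3,b_3}W$. The same argument shows that this surface also
has degree at most $D$. Finally,
\[ |a_3|\ge\frac n{1600}\ge L\Bigl(2\ve+\frac{\log d}m\Bigr)n
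=L\log D,\]
provided $m$ was chosen large and $\ve$ small. Proposition
\ref{rigid} now proves Theorem \ref{nf}, and with it Theorems
\ref{main} and \ref{generic}. \qed

\end{document}
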